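\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,times,amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hw}{hw}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Exp}{Exp}
\newcommand{\gw}{\mathrm{gw}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\an}{\mathfrak{an}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
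\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Tropical limits of Ginzburg-Weinstein diffeomorphisms\\ for all compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Alekseev, Lane and Li for every compact connected Lie group $K$: for each reduced word, there is a Ginzburg-Weinstein diffeomorphism $\fk^*\to K^*$ whose scaling limit in cluster coordinates is a Poisson isomorphism from an open dense subset of $\fk^*$ onto the partial tropicalization $\cC\times T^m$. We also construct one explicit Ginzburg-Weinstein diffeomorphism that has a limit for all reduced words at once, with open dense image. Its limiting action coordinates extend to a continuous proper map from $\fk^*$ onto $\overline{\cC}$. The resulting integrable system has action-angle coordinates on a dense subset of every coadjoint orbit, regular or not, and its base is the space of Lakshmibai-Seshadri paths.
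\end{abstract}

\section{Introduction}\label{s1}

Let $\fk$ be the Lie algebra of a compact connected Lie group $K$, and equip $\fk^*$ with its Lie-Poisson structure $\pi_{\fk^*}$. For unitary and orthogonal groups, $\fk^*$ carries the Gelfand-Zeitlin integrable system of Guillemin and Sternberg \cite{GS}. This system has action-angle coordinates on an open dense set, and its action coordinates extend to a continuous map from $\fk^*$ onto a polyhedral cone. Alekseev, Lane and Li \cite{ALL} proposed that Poisson-Lie theory should produce such systems for every $K$.

In more detail, let $(K^*,\pi)$ be the dual Poisson-Lie group. A \emph{Ginzburg-Weinstein diffeomorphism} is a Poisson isomorphism $\gw\colon\fk^*\to K^*$; these exist by \cite{GW}. The map $\gw_t(x)=\gw(tx)$ takes $\pi_{\fk^*}$ to $t\pi$. Let $n$ be the rank of $K$ and $m$ the number of positive roots. Each reduced word for the longest element $w_0$ of the Weyl group $W$ gives a $t$-dependent cluster chart $\Delta_t$ on $K^*$, with values in $\R^{n+m}\times T^m$. By \cite{AD,ABHL1}, $(\Delta_t)_*(t\pi)$ converges as $t\to\infty$ to a constant Poisson structure $\pi_\infty$ on $\cC\times T^m$, where $\cC$ is an open polyhedral cone.

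\begin{conjecture}\cite[Conjecture 1.1]{ALL}\label{conj}
For a suitable $\gw$, the maps $\Delta_t\circ\gw_t$ converge on an open dense subset $\cU\subseteq\fk^*$ to a Poisson isomorphism $(\cU,\pi_{\fk^*})\to(\cC\times T^m,\pi_\infty)$.
\end{conjecture}

The words ``for a suitable $\gw$'' cannot be omitted (Remark \ref{rem:bad}). The main theorem of \cite{ALL} is the case $K=U(n)$, for the standard reduced word and the diffeomorphism of \cite{AM}. For general $K$, the closest earlier results are those of Alekseev, Hoffman, Lane and Li \cite{AHLL1,AHLL2}. They embed action-angle charts of almost full volume into each regular coadjoint orbit, and they record that no choice of $\gw$ with a limit is known \cite[Remark 1.7]{AHLL2}. Hoffman and Lane \cite{HL} constructed continuous integrable systems on $\fk^*$ with dense action-angle charts for all $K$, by toric degeneration and without Ginzburg-Weinstein maps. For $U(n)$, the asymptotics of the Ginzburg-Weinstein maps defined by Stokes data are studied in \cite{ANXZ}. Our first result is the conjecture in full.

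\begin{theorem}\label{thm:A}
Conjecture \ref{conj} holds for every compact connected $K$ and every reduced word. The convergence is $C^\infty$ on compact subsets of $\cU$, with error $O(1/t)$, and $\cU$ has full measure in every regular coadjoint orbit.
\end{theorem}

The map in Theorem \ref{thm:A} depends on the word, and the theorem says nothing outside $\cU$. Our second result addresses both points. Identify $K^*=AN$ with the symmetric space $K^{\mathbb C}/K$. For $b\in K^*$, let $b_u$, $0\leq u\leq1$, be the geodesic from the unit to $b$. Let $\Pi_b(u)\in\fa=\operatorname{Lie}(A)$ be the logarithm of the $A$-component of $b_u$, and define a vector field $Z$ on $K^*$ by
\begin{equation}\label{eq:Z}
Z(b)\,b^{-1}=\int_0^1\dot b_u\,b_u^{-1}\,du .
\end{equation}
We show that there is a Ginzburg-Weinstein diffeomorphism $\gw^0$ that takes the Euler vector field to $Z$.

Let $\cO_\lambda$ be the coadjoint orbit through a dominant $\lambda\in\fa$. Give $W\lambda$ the Bruhat order, with $\lambda$ minimal. A (real) \emph{Lakshmibai-Seshadri path} of shape $\lambda$ is a piecewise linear path $[0,1]\to\fa$, starting at $0$, whose successive velocities form an increasing chain in $W\lambda$ (cf.\ \cite{Li}).

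\begin{theorem}\label{thm:B}
The diffeomorphism $\gw^0$ has the following properties.
\begin{enumerate}
\item[(i)] There are a constant $C$ and a continuous map $x\mapsto\Pi^\infty_x$ from $\fk^*$ to $C([0,1],\fa)$ such that
\[
\bigl|t^{-1}\Pi_{\gw^0_t(x)}(s)-\Pi_x^\infty(s)\bigr|\leq C/t\qquad\text{for all }x\in\fk^*,\ s\in[0,1],\ t>0.
\]
\item[(ii)] For every dominant $\lambda$, $\Pi^\infty$ maps $\cO_\lambda$ onto the set of Lakshmibai-Seshadri paths of shape $\lambda$. An open subset of full measure in $\cO_\lambda$ is a disjoint union of action-angle charts
\[
\Bigl(\{0<s_1<\dots<s_d<1\}\times T^d,\ \textstyle\sum_j\kappa_j\,ds_j\wedge d\phi_j\Bigr),\qquad 2d=\dim\cO_\lambda,
\]
one for each maximal chain in $W\lambda$. The $\kappa_j$ are positive constants, and the $s_j$ are the break times of $\Pi^\infty_x$.
\item[(iii)] For every reduced word, $\Delta_t\circ\gw^0_t$ converges on an open dense subset of $\fk^*$, in the sense of Theorem \ref{thm:A}, to a Poisson isomorphism onto an open dense subset of $\cC\times T^m$.
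\item[(iv)] The action coordinates of this limit extend to a continuous proper surjection $F\colon\fk^*\to\overline\cC$. It is given in terms of $\Pi^\infty$ by formula \eqref{eq:M}, and it has the same fibers as $\Pi^\infty$. In particular, the fibers do not depend on the word.
\end{enumerate}
\end{theorem}

The two theorems cannot be merged into a statement about all words: already for $SU(3)$, no single diffeomorphism satisfies Conjecture \ref{conj} for both reduced words (Proposition \ref{prop:su3}).

\begin{example}
Let $K=SU(2)$ and $r=\sqrt{h^2+|z|^2}$. The flow of $Z$ rescales the logarithms of the diagonal entries and of the singular values of $b$, and it preserves $\arg b_{12}$. Hence
\[
x=\begin{pmatrix}h&z\\ \bar z&-h\end{pmatrix},\qquad
\gw^0_t(x)=\begin{pmatrix}e^{th}&\frac{z}{|z|}\sqrt{2\cosh 2tr-2\cosh 2th}\\0&e^{-th}\end{pmatrix}.
\]
The first diagonal entry of $\Pi_x^\infty$ has slope $r$ until the time $s_1=(r+h)/2r$, and slope $-r$ afterwards. The limiting action coordinates of $b_{12}$ and $b_{22}$ are $r$ and $-h$.
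\end{example}

Section \ref{s2} relates $K^*$ to the Toda flow and constructs $\gw^0$. Section \ref{s3} recalls the results on cluster coordinates that we use and gives a criterion for convergence. Theorem \ref{thm:A} is proved in Section \ref{s4}, by adding a Hamiltonian vector field to $Z$. Parts (i) and (ii) of Theorem \ref{thm:B} are proved in Section \ref{s5}, which makes no use of cluster theory, and parts (iii) and (iv) in Section \ref{s6}. Table \ref{table} collects the notation.

\begin{table}[!h]
\caption{List of notation.}\label{table}
\centering
\begin{tabular}{ll}
$b_u,\ k_u,\ x_u$ & Defined by $ke^{u\lambda}=b_uk_u$ and $x_u=\Ad_{k_u}\lambda$\\
$\omega,\ \omega_D$ & Symplectic forms of coadjoint orbits and of dressing orbits\\
$\vartheta,\ \Omega$ & The forms \eqref{eq:theta} on $K\times\fa$\\
$V_i,\ \varpi_i,\ v_i$ & Fundamental representation, its highest weight, a lowest weight unit vector\\
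$\zeta_a,\ \varphi_a$ & Defined by $\Delta_a=e^{\zeta_a+\sqrt{-1}\varphi_a}$, so that $\Delta_t=(\zeta/t,\varphi)$\\
$\cE$ & The Euler vector field $\sum\zeta_a\,\partial/\partial\zeta_a$\\
$\approx$ & Equality up to exponentially small terms (Section \ref{s3.1})
\end{tabular}
\end{table}

\section{Toda and Ginzburg-Weinstein}\label{s2}

We first fix conventions and recall the Toda flow. We then express the symplectic forms of dressing orbits as averages along this flow, and use this to construct $\gw^0$.

\subsection{The dual group and the Toda flow}

The spaces $\fk^*$ and $K^*$ depend only on $\fk$ and its invariant scalar product. The center splits off from both as a factor with zero bracket, on which we use the exponential map. We may therefore assume that $K$ is semisimple and simply connected.

Let $G=K^{\mathbb C}=ANK$ be an Iwasawa decomposition, $T\subseteq K$ the maximal torus, and $B=TAN$. Write $g\mapsto g^\dagger$ for the antiholomorphic anti-involution that inverts $K$. Put $\fp=\sqrt{-1}\,\fk$ and $\an=\fa\oplus\fn$. Let $\pair\cdot\cdot$ be the imaginary part of an invariant complex bilinear form on $\fg$ that is positive on $\fp$. The subalgebras $\fk$ and $\an$ are isotropic, and the pairing identifies $\fk^*$ with $\fp$. We write $\pr_\fk$, $\pr_\an$ for the projections of $\fg=\fk\oplus\an$. An element of $\fp$ has the form $x=\pr_\fa x+x^++(x^+)^\dagger$ with $x^+\in\fn$, and then $\pr_\fk x=(x^+)^\dagger-x^+$.

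The dressing action of $K$ on $K^*=AN$ comes from $AN\cong G/K$. Let $\Exp(x)$ be the $AN$-component of $e^x$; the map $\Exp\colon\fp\to K^*$ is an equivariant diffeomorphism. For $f\in C^\infty(K^*)$, define $\nabla f\colon K^*\to\fk$ by $df=\pair{db\,b^{-1}}{\nabla f}$. The Poisson structure $\pi$ is characterized by the fact that the Hamiltonian vector field $X_f$ at $b$ is the dressing vector field of $\nabla f(b)$ \cite{LW}. Its leaves are the dressing orbits, and their symplectic forms satisfy $\iota_{X_f}\omega_D=df$. Its linearization at the unit is $\pi_{\fk^*}$, whose leaves have the form $\omega([\xi,x],[\eta,x])=\pair x{[\xi,\eta]}$. Other conventions change both structures by a common constant, which does not affect our statements.

For $(k,\lambda)\in K\times\fa$ and $u\in\R$, write
\[
ke^{u\lambda}=b_uk_u\quad(b_u\in AN,\ k_u\in K),\qquad x_u=\Ad_{k_u}\lambda,\qquad x=x_0,\qquad b=b_1 .
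\]
Then $b_u=\Exp(ux)$ is the geodesic of the introduction. Differentiating in $u$ gives
\begin{equation}\label{eq:toda}
b_u^{-1}\dot b_u=\pr_\an x_u,\qquad \dot k_uk_u^{-1}=\pr_\fk x_u,\qquad \Pi_b(s)=\int_0^s\pr_\fa x_u\,du.
\end{equation}
So $x_u=\tau_u(x)$, where $\tau_u$ is the flow of the Toda equation $\dot x=[\pr_\fk x,x]$; this is the factorization method of \cite{Sy}. If $v$ is a lowest weight vector of weight $\gamma$ in a representation of $G$, then applying $\dagger$ to the factorization gives
\begin{equation}\label{eq:vector}
e^{u\lambda}k^{-1}v=e^{\gamma(\Pi_b(u))}\,k_u^{-1}v .
\end{equation}
Representations carry $K$-invariant Hermitian products $(\cdot,\cdot)$. The letter $C$ denotes constants.

\begin{lemma}\label{lem:length}
There is a constant $C$ such that $\int_\R|x_u^+|\,du\leq C$ for all $x\in\fp$. Moreover, there is a linear function on $\fp$ that increases strictly along every nonconstant Toda trajectory.
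\end{lemma}

\begin{proof}
Let $v$ be a lowest weight unit vector of regular weight, and put $\sigma(u)=|x_u^+v|$. Since $\fn$ acts injectively on $v$, we have $|x_u^+|\leq C\sigma(u)$. Now $\sigma^2=|x_uv|^2-(v,x_uv)^2$ is the variance of $\lambda$ in the unit vector $k_u^{-1}v$. Expand $k^{-1}v$ in an orthonormal eigenbasis of $\lambda$, with coefficients $a_j$ and eigenvalues $\mu_j$. By \eqref{eq:vector}, $\sigma^2=\sum_{i<j}p_ip_j(\mu_i-\mu_j)^2$, where the probabilities $p_j$ are proportional to $|a_j|^2e^{2u\mu_j}$. Hence
\[
\sigma(u)\leq\sum\frac{|\mu_i-\mu_j|}{2\cosh\bigl(u(\mu_i-\mu_j)+\log|a_i/a_j|\bigr)},
\]
summed over $i<j$ with $a_ia_j\neq0$. Each term has integral at most $\pi/2$. Finally, the derivative of $(v,x_uv)=\sum p_j\mu_j$ is $2\sigma^2$.
\end{proof}

\subsection{An explicit Ginzburg-Weinstein diffeomorphism}

On $K\times\fa$, define
\begin{equation}\label{eq:theta}
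\vartheta=\int_0^1\pair\lambda{k_u^{-1}dk_u}\,du,\qquad\Omega=-d\vartheta .
\end{equation}
For a tangent vector $\delta$, put $w_u=(\delta k_u)k_u^{-1}$ and $\mu_u=\Ad_{k_u}\delta\lambda$. Primes refer to a second tangent vector $\delta'$. By the Maurer-Cartan equation,
\begin{equation}\label{eq:Omega}
\Omega(\delta,\delta')=\int_0^1\Bigl(\pair{x_u}{[w_u,w_u']}-\pair{\mu_u}{w'_u}+\pair{\mu'_u}{w_u}\Bigr)du .
\end{equation}
For $\xi\in\fk$ and $\eta\in\ft$, let $\xi^R=(\xi k,0)$ and $\eta^L=(k\eta,0)$.

\begin{lemma}\label{lem:moment}
We have $\iota_{\xi^R}\Omega=\pair{db\,b^{-1}}\xi$ and $\vartheta(\xi^R)=\pair{Z(b)b^{-1}}\xi$. Also, $\vartheta(\eta^L)=\pair\lambda\eta$ and $\iota_{\eta^L}\Omega=d\pair\lambda\eta$.
\end{lemma}

\begin{proof}
Let $\delta=\xi^R$ and $\beta=b_u^{-1}\dot b_u$. Then $w_u=\pr_\fk\Ad_{b_u^{-1}}\xi$, so $\dot w_u=-\pr_\fk[\beta,w_u]$. For any $\delta'$, put $y_u=b_u^{-1}\delta'b_u$. Varying $ke^{u\lambda}=b_uk_u$ gives
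\[
y_u+w_u'=\Ad_{b_u^{-1}}(w_0'+u\mu_0'),\qquad\text{so}\qquad \dot y_u=-[\beta,y_u]-\pr_\an[\beta,w'_u]+\pr_\an\mu'_u .
\]
By invariance of the pairing, isotropy, and \eqref{eq:toda},
\[
\tfrac d{du}\pair{w_u}{y_u}=\pair{x_u}{[w_u,w'_u]}+\pair{\mu'_u}{w_u}.
\]
Since $y_0=0$, formula \eqref{eq:Omega} gives $\Omega(\xi^R,\delta')=\pair{w_1}{y_1}=\pair{(\delta'b)b^{-1}}\xi$. Next,
\[
\vartheta(\xi^R)=\int_0^1\pair{x_u}{w_u}\,du=\int_0^1\pair{\beta}{\Ad_{b_u^{-1}}\xi}\,du=\pair{Z(b)b^{-1}}\xi .
\]
Right multiplication by $T$ commutes with $k\mapsto k_u$ and preserves $\vartheta$, which gives the last two formulas.
\end{proof}

In particular, $\Omega$ restricts on $K\times\{\lambda\}$ to the pull-back of $\omega_D$. Thus, for every $\lambda$,
\begin{equation}\label{eq:average}
\Exp^*\omega_D=\int_0^1\tau_u^*\omega\,du\qquad\text{on }\cO_\lambda .
\end{equation}

Call a vector field $Z'$ on $K^*$ \emph{admissible} if $L_{Z'}\pi=-\pi$ and, in the coordinate $x=\Exp^{-1}(b)$, the vector field $Z'(x)-x$ is tangent to the orbits and is $O(|x|^2)$ at $0$. Such a field is complete. The next lemma is a form of the Moser argument of \cite{A}, phrased with Euler-like vector fields as in \cite{BLM}.

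\begin{lemma}\label{lem:gw}
Every admissible $Z'$ determines a Ginzburg-Weinstein diffeomorphism $\gw$ such that $s\mapsto\gw(e^sx)$ is a trajectory of $Z'$ for all $x$, and $\gw(\cO_\lambda)=\Exp(\cO_\lambda)$ for all $\lambda$.
\end{lemma}

\begin{proof}
The vector field $Y_t(x)=t^{-2}(Z'(tx)-tx)$ is smooth in $(t,x)\in\R\times\fp$ and tangent to the orbits. Let $f_t$ be its flow, with $f_0=\mathrm{id}$, and put $\gw=\Exp\circ f_1$. Uniqueness of solutions gives $f_1(tx)=tf_t(x)$, and $t\frac{d}{dt}(tf_t(x))=Z'(tf_t(x))$. So $\gw$ takes the Euler field to $Z'$. The coefficients of $\gw^*\pi$ are therefore smooth and homogeneous of degree one, hence linear. Since $d_0f_1=\mathrm{id}$, we get $\gw^*\pi=\pi_{\fk^*}$.
\end{proof}

\begin{proposition}\label{prop:Z}
The vector field \eqref{eq:Z} is admissible. If $\delta,\delta'$ are tangent to $K\times\fa$ with $\delta\lambda=\lambda$ and $\delta'\lambda=0$, then
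\begin{equation}\label{eq:star}
\omega_D(\delta b-Z,\ \delta'b)=\int_0^1\pair{x_u}{[w_u,w'_u]}\,du=\int_0^1\omega(\delta x_u-x_u,\ \delta'x_u)\,du .
\end{equation}
\end{proposition}

\begin{proof}
Over the open Weyl chamber, the fibers of $(k,\lambda)\mapsto b$ are the right $T$-orbits. By Lemma \ref{lem:moment}, a vector in the kernel of $\Omega$ is tangent to such an orbit, and hence vanishes. So $\Omega$ is symplectic there. The Hamiltonian vector field of $f(b)$ is $(\nabla f)^R$, so the map to $K^*$ is Poisson.

Define $\tilde Z$ by $\iota_{\tilde Z}\Omega=-\vartheta$, so that $L_{\tilde Z}\Omega=\Omega$. Pairing with $\xi^R$ shows that $\tilde Z$ projects to $Z$. Pairing with $\eta^L$ shows that $\tilde Z\lambda=\lambda$. Hence $L_Z\pi=-\pi$, and $Z(x)-x$ annihilates invariant polynomials, first on the regular set and then everywhere by continuity. Invariant polynomials separate orbits, so $Z(x)-x$ is tangent to them. The right trivializations of $Z$ and of the Euler field are both $\pr_\an x+O(|x|^2)$. Thus $Z$ is admissible.

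For \eqref{eq:star}, write $\delta'=\xi^R$. By \eqref{eq:Omega} and Lemma \ref{lem:moment}, the first integral equals
\[
\Omega(\delta,\delta')+\vartheta(\delta')=-\pair{(\delta b-Z)b^{-1}}\xi=\omega_D(\delta b-Z,\delta'b).
\]
The second integral equals the first because $\delta x_u=x_u+[w_u,x_u]$ and $\delta'x_u=[w'_u,x_u]$.
\end{proof}

We define $\gw^0$ by applying Lemma \ref{lem:gw} to $Z$.

\section{Cluster coordinates and a convergence criterion}\label{s3}

\subsection{The criterion}\label{s3.1}

Let $\cD\subseteq\R^N\times T^d$ be open and invariant under $(\zeta,\varphi)\mapsto(t\zeta,\varphi)$ for $t>0$. A smooth function $f$ is \emph{negligible} on $\cD$ if, for each compact $Q\subseteq\cD$, the function $f(t\zeta,\varphi)$ is defined near $Q$ for large $t$, and each of its $C^l(Q)$ norms decays exponentially in $t$. We write $\approx$ for equality up to negligible coefficients. Negligible functions stay negligible under differentiation, and under multiplication by functions whose derivatives grow polynomially.

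\begin{lemma}\label{lem:limit}
Let $Z'$ be a complete vector field on a manifold, and let $p_t$ be the image of $p$ under its flow at time $\log t$. Suppose that in some chart $(\zeta,\varphi)$ we have
\[
Z'\approx\cE+\sum_aS_a(\zeta,\varphi)\frac{\partial}{\partial\zeta_a}\qquad\text{on }\cD,
\]
where the $S_a$ are smooth on $\cD$ and homogeneous of degree $0$ in $\zeta$. Then there is an open set $U$ on which $\Phi_t(p)=(\zeta(p_t)/t,\varphi(p_t))$ converges to a diffeomorphism $\Phi_\infty\colon U\to\cD$. The convergence is $C^\infty$ on compact sets, with error $O(1/t)$.
\end{lemma}

\begin{proof}
We have $\partial_t\Phi_t=Y_t\circ\Phi_t$, where
\[
Y_t(z,\varphi)=\bigl(t^{-2}(Z'\zeta-\zeta),\ t^{-1}Z'\varphi\bigr)(tz,\varphi).
\]
This vector field is $O(t^{-2})$ in every $C^l$ norm on compact subsets of $\cD$. Let $Q$ be open and relatively compact in $\cD$. For $t\geq t_0(Q)$, the flow $g_{t,t'}$ of $Y$ is then defined near $\overline Q$ for all $t'\geq t$. It is $O(1/t)$-close to the identity in each $C^l$ norm, and it converges to a map $g_{t,\infty}$ with error $O(1/t')$. Increasing $t_0(Q)$, we may assume that $g_{t,\infty}$ embeds $Q$ into $\cD$.

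Let $U$ be the union of the open sets $\Phi_t^{-1}(Q)$ with $t\geq t_0(Q)$. On each of them, $\Phi_\infty=g_{t,\infty}\circ\Phi_t$ is an embedding. Any two points of $U$ lie in a common such set, so $\Phi_\infty$ is injective. Any given point of $Q$ lies in $g_{t,\infty}(Q)$ for large $t$, and $\Phi_t$ maps onto $Q$ because $Z'$ is complete. So $\Phi_\infty$ is surjective.
\end{proof}

\subsection{Cluster charts}

Fix a reduced word $(i_1,\dots,i_m)$ for $w_0$. Consider the $n+m$ generalized minors
\[
\Delta_{-i}=\Delta_{\varpi_i,\,w_0\varpi_i}\quad(1\leq i\leq n),\qquad
\Delta_a=\Delta_{s_{i_1}\cdots s_{i_a}\varpi_{i_a},\ w_0\varpi_{i_a}}\quad(1\leq a\leq m).
\]
Each is a matrix coefficient $\Delta_a(b)=(e_a,bv_i)$ of a fundamental representation, where $e_a$ is an extremal weight unit vector, and each is real on the split real form. They form a cluster: they are coordinates on an open torus in $B$, and every regular function on $B$ is a Laurent polynomial in them \cite{BFZ}. Exactly $n$ of them are principal minors, and these are positive on $K^*$. Writing $\Delta_a=e^{\zeta_a+\sqrt{-1}\varphi_a}$ identifies an open dense subset of $K^*$ with $\R^{n+m}\times T^m$, and we put $\Delta_t=(\zeta/t,\varphi)$. Define $\hw\colon\R^{n+m}\to\fa$ by $\varpi_i(\hw\zeta)=\zeta_{-i}$.

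We use the following results, which are collected in \cite[\S\S2.2--2.3]{AHLL1}. That paper works in the opposite Borel subgroup with parameter $s=-t$; our conventions are obtained by conjugating with a lift of $w_0$.

\begin{theorem}\cite{ABHL1,ABHL2}\label{thm:cited}
There are an open convex polyhedral cone $\cC\subseteq\R^{n+m}$ and a constant Poisson structure $\pi_\infty$, with $\{\zeta_a,\zeta_{a'}\}_\infty=\{\varphi_a,\varphi_{a'}\}_\infty=0$, such that:
\begin{enumerate}
\item[(a)] For $\zeta\in\cC$, the coefficients of $\pi$ at $(t\zeta,\varphi)$ converge as $t\to\infty$ to those of $\pi_\infty$.
\item[(b)] For $\zeta\in\cC$, the operator $b/\Delta_{-i}(b)$ on $V_i$, evaluated at $(t\zeta,\varphi)$, converges to $(v_i,\cdot)\,e_{-i}$.
\item[(c)] The map $\hw$ takes $\cC$ onto the open Weyl chamber, and its fibers in $\cC$ are bounded. The leaves of $(\cC\times T^m,\pi_\infty)$ are the fibers of $\hw$, and the leaf over $\lambda$ has the same symplectic volume as $\cO_\lambda$.
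\end{enumerate}
\end{theorem}

By (c), $\hw$ is proper on $\overline\cC$. A \emph{small monomial} is a Laurent monomial in the $\Delta_a,\overline\Delta_a$ whose absolute value is $e^{\ell(\zeta)}$, with $\ell<0$ on $\cC$. It is negligible on $\cC\times T^m$, and on $\zeta_0+\cC$ it is bounded by $e^{\ell(\zeta_0)}$.

\begin{lemma}\label{lem:chart}
We have $\pi\approx\pi_\infty$ on $\cC\times T^m$. There is $\zeta_0\in\cC$ such that on $(\zeta_0+\cC)\times T^m$ we can write $b=\Exp(\Ad_k\lambda)$, with $\lambda$ regular dominant and $k=\exp Y$, $Y\in\ft^\perp\subseteq\fk$. Here $Y$ and $\lambda-\hw\zeta$ are convergent power series, without constant term, in finitely many small monomials.
\end{lemma}

\begin{proof}
The functions in (a) and (b) are Laurent polynomials in $\Delta_a,\overline\Delta_a$. Write one of them as $\sum_\ell e^{\ell(\zeta)}g_\ell(\varphi)$. If an exponent that occurs were positive somewhere on $\cC$, the function would be unbounded along a generic nearby ray. So each exponent is zero or negative on $\cC$, and the function is its limit plus a linear combination of small monomials. This gives $\pi\approx\pi_\infty$.

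It also shows that $bb^\dagger/|\Delta_{-i}|^2$, acting on $V_i$, is a polynomial in small monomials whose constant term is the projection onto $\mathbb Ce_{-i}$. Its top eigenvalue $e^{2\varpi_i(\lambda)-2\zeta_{-i}}$ is therefore simple when the monomials are small enough. This eigenvalue and its eigenline $\mathbb C\,ke_{-i}$ depend analytically on the monomials. The $n$ eigenlines determine $kT$, since they embed $K/T$ analytically in a product of projective spaces.
\end{proof}

From now on we replace the coordinates $\zeta_{-i}$ by the Casimir functions $\varpi_i(\lambda)$. For large $\zeta_0$ this change is uniformly $C^1$-small, so after enlarging $\zeta_0$ again we have a chart with image $(\zeta_0+\cC)\times T^m$. The change is negligible, so it affects neither $\pi\approx\pi_\infty$ nor any of the limits below. In the new chart $\lambda=\hw\zeta$ exactly.

Let $\mathsf s(\zeta,\varphi)=(k,\lambda)$ be the section of $K\times\fa\to K^*$ given by Lemma \ref{lem:chart}.

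\begin{lemma}\label{lem:lift}
Let $f$ be $\log|\Delta_a|$ or $\varphi_a$. Then $(\nabla f)^R=\mathsf s_*X_f+\eta_f^L$ along $\mathsf s$, where $\eta_f\in\ft$ is constant up to a negligible term. Consequently, for each constant vector field $v$ tangent to the leaves, $\iota_v\mathsf s^*\Omega$ is a constant $1$-form up to a negligible term.
\end{lemma}

\begin{proof}
Both $(\nabla f)^R$ and $\mathsf s_*X_f$ project to $X_f$, so they differ by some $\eta_f^L$. This means that $\nabla f=(X_fk)k^{-1}+\Ad_k\eta_f$. Since $k\approx1$ and $X_f$ is constant up to negligible terms, $\eta_f$ agrees up to a negligible term with the $\ft$-component of $\nabla f$. That component is the derivative of $f$ under left multiplication by $A$, which is constant.

By Lemma \ref{lem:moment}, $\iota_{X_f}\mathsf s^*\Omega=df-\pair{d\lambda}{\eta_f}$. Finally, $v$ is a combination of the $X_f$ whose coefficients are constant up to negligible terms.
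\end{proof}

\begin{proposition}\label{prop:criterion}
Let $Z'$ be admissible, with Ginzburg-Weinstein diffeomorphism $\gw$. Suppose that $Z'$ satisfies the hypothesis of Lemma \ref{lem:limit} on a subset $\cD\subseteq\cC\times T^m$ of full measure. Then $\Delta_t\circ\gw_t$ converges on an open dense set $\cU\subseteq\fk^*$ to a Poisson isomorphism $\cU\to\cD$. If $\cD=\cC\times T^m$, then $\cU$ has full measure in every regular orbit.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:gw}, $\Delta_t\circ\gw_t=\Phi_t\circ\gw$, which converges on $\cU=\gw^{-1}(U)$ to a diffeomorphism onto $\cD$. These maps take $\pi_{\fk^*}$ to $(\Delta_t)_*(t\pi)$, which converges to $\pi_\infty$ on compact sets because $\pi\approx\pi_\infty$. So the limit is Poisson. It maps $\cU\cap\cO_\lambda$ symplectically onto $\cD\cap\hw^{-1}(\lambda)$. By Theorem \ref{thm:cited}(c), $\cU$ has full measure in $\cO_\lambda$ whenever $\cD$ has full measure in $\hw^{-1}(\lambda)$. This holds for almost all $\lambda$, and for all regular $\lambda$ if $\cD=\cC\times T^m$.
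\end{proof}

\section{Convergence on the whole cone}\label{s4}

In this section we prove Theorem \ref{thm:A} and show that the diffeomorphism must depend on the word.

\begin{proposition}\label{prop:h}
There are a smooth function $h$ on $(\zeta_0+\cC)\times T^m$ and constants $S_a$ such that $Z+X_h\approx\cE+\sum S_a\,\partial/\partial\zeta_a$ on $\cC\times T^m$.
\end{proposition}

\begin{proof}
Put $\alpha=\mathsf s^*\vartheta$ and $\Omega'=\mathsf s^*\Omega=-d\alpha$. Let $R_\theta$ be the rotation of one angle $\varphi_a$, with generator $\partial$. Integration by parts and Cartan's formula give
\[
\alpha-\frac1{2\pi}\int_0^{2\pi}R_\theta^*\alpha\,d\theta=\int_0^{2\pi}\frac{\theta-\pi}{2\pi}\,R_\theta^*\bigl(d\iota_\partial\alpha-\iota_\partial\Omega'\bigr)\,d\theta .
\]
The weight has mean zero, so by Lemma \ref{lem:lift} the term $\iota_\partial\Omega'$ contributes a negligible form. Averaging preserves the conclusion of that lemma. Treating the angles one after another, we obtain $\alpha\approx\bar\alpha+dh$, where $\bar\alpha$ is the average of $\alpha$ over $T^m$ and $h$ is smooth.

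Complex conjugation with respect to the split real form preserves $K$ and $N$, fixes $A$, and changes the sign of $\pair\cdot\cdot$. It commutes with $\mathsf s$ and acts in the chart by $\varphi\mapsto-\varphi$. So it takes $\alpha$ to $-\alpha$. Therefore $\bar\alpha$ has no $d\zeta$ terms:
\[
\bar\alpha=\sum_aI_a(\zeta)\,d\varphi_a .
\]
The form $dI_a$ is the average of $\iota_{\partial/\partial\varphi_a}\Omega'$, so $dI_a\approx dL_a$ for a linear function $L_a$. Along each ray in $\cC$, the difference $I_a-L_a$ converges exponentially. Its limit has zero differential, so it is a constant $c_a$. Thus
\[
\alpha-dh\approx\sum_a(L_a+c_a)\,d\varphi_a .
\]

Let $v$ be a constant vector field tangent to the leaves. By Lemma \ref{lem:lift}, $\iota_v\Omega'$ agrees with its average up to a negligible term. Hence $\iota_v\Omega'\approx-\iota_v\sum dL_a\wedge d\varphi_a$, and
\[
\Omega'(\cE,v)\approx-\sum_aL_a\,d\varphi_a(v).
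\]
The vector field $\tilde Z$ from the proof of Proposition \ref{prop:Z} differs from $\mathsf s_*Z$ by some $\eta^L$, and $\Omega(\eta^L,\mathsf s_*v)=0$. So $\Omega'(Z,v)=-\alpha(v)$. Also $\Omega'(X_h,v)=dh(v)$. Since $Z\lambda=\cE\lambda=\lambda$, the field $Z+X_h-\cE$ is tangent to the leaves, and we conclude that
\[
\omega_D(Z+X_h-\cE,\ v)\approx-\sum_ac_a\,d\varphi_a(v).
\]
The claim follows because $\pi\approx\pi_\infty$, and $\pi_\infty$ sends each $d\varphi_a$ to a constant combination of the $\partial/\partial\zeta_{a'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a smooth function $\chi(\zeta)$ that equals $1$ on $3\zeta_0+\cC$ and is supported in $2\zeta_0+\overline\cC$. Since $\hw$ is proper on $\overline\cC$, the set $(2\zeta_0+\overline\cC)\times T^m$ is closed in $K^*$. It does not contain the unit. So $\chi h$ extends by zero to a smooth function on $K^*$ that vanishes near the unit, and $Z'=Z+X_{\chi h}$ is admissible. For a compact set $Q\subseteq\cC$ we have $\chi=1$ near $tQ$ when $t$ is large. By Proposition \ref{prop:h}, Proposition \ref{prop:criterion} applies to $Z'$ with $\cD=\cC\times T^m$.
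\end{proof}

\begin{proposition}\label{prop:su3}
For $K=SU(3)$, no Ginzburg-Weinstein diffeomorphism satisfies Conjecture \ref{conj} for both reduced words.
\end{proposition}

\begin{proof}
The two clusters share $A_1=b_{13}$, $A_2=\Delta_{12,23}$, $A_3=b_{33}$ and $A_4=\Delta_{23,23}$. The remaining variables $X=b_{23}$ and $X'=\Delta_{13,23}$ satisfy
\[
XX'=A_1A_4(1+y),\qquad y=A_2A_3/A_1A_4 .
\]
Suppose that both limits $\Phi\colon\cU\to\cC\times T^3$ and $\Phi'\colon\cU'\to\cC'\times T^3$ exist and are isomorphisms. Let $L$ and $\psi$ be the limits of $t^{-1}\log|y|$ and $\arg y$. They are linear in the shared coordinates. On $\cU\cap\cU'\cap\{L\neq0\}$, the exchange relation gives
\[
\zeta_{X'}=\zeta_{A_1}+\zeta_{A_4}-\zeta_X+\max(L,0),\qquad
\varphi_{X'}=\varphi_{A_1}-\varphi_X+\begin{cases}\psi,&L>0,\\0,&L<0.\end{cases}
\]
The first formula defines a homeomorphism of $\R^5$. By density it maps $\overline\cC$ onto $\overline{\cC'}$, and hence $\cC$ onto $\cC'$.

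Here $\cC$ is the open Gelfand-Zeitlin cone \cite{AD}, and the pattern with rows $(2,0,-2)$, $(1,-1)$, $(0)$ satisfies $L=0$. So there is $p\in\cU$ with $L=0$ and $\psi\neq0$ modulo $2\pi$. Approach $p$ through $\cU\cap\cU'$, once with $L>0$ and once with $L<0$. The values of $\Phi'$ converge to two distinct points of $\cC'\times T^3$. By continuity, $(\Phi')^{-1}$ sends both to $p$, which is a contradiction.
\end{proof}

\begin{remark}\label{rem:bad}
For nonabelian $K$, some Ginzburg-Weinstein diffeomorphisms have no limit. For generic $\eta\in\ft$, precompose $\gw^0$ with the Poisson automorphism $x\mapsto\Ad_{\exp(|x|^2\eta)}x$. Since $\gw^0$ is $T$-equivariant, this shifts each angle by a nonzero constant times $t^2|x|^2$. By Theorem \ref{thm:B}(iii), the shifted angles diverge on an open dense set.
\end{remark}

\section{Convergence of paths}\label{s5}

We prove Theorem \ref{thm:B}(i) by an estimate that is uniform on all of $K^*$, and Theorem \ref{thm:B}(ii) by gluing Toda trajectories. Kapovich and Millson \cite{KM} obtained paths in an analogous way, by projecting geodesics in Euclidean buildings.

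\subsection{A uniform estimate}

\begin{proposition}\label{prop:uniform}
There is a constant $C$ such that the function $b\mapsto\Pi_b(s)$ satisfies $|Z\Pi(s)-\Pi(s)|\leq C$ on $K^*$, for all $s\in[0,1]$.
\end{proposition}

\begin{proof}
Since $Z(x)-x$ is tangent to the orbits, there is a tangent vector $\delta$ at $(k,\lambda)$ with $\delta\lambda=\lambda$ and $\delta b=Z$. Put $m_u=k_u^{-1}\delta k_u$ and $\nu_u=k_u^{-1}\dot k_u$. Differentiating $ke^{u\lambda}=b_uk_u$ along $\delta$ and in $u$ gives
\[
m_0+u\lambda=\Ad_{k^{-1}}\bigl((\delta b_u)b_u^{-1}\bigr)+e^{u\ad\lambda}m_u,\qquad
\lambda=\Ad_{k^{-1}}\bigl(\dot b_ub_u^{-1}\bigr)+e^{u\ad\lambda}\nu_u .
\]
Let $r_s\in\fg$ solve $\dot r=-[\lambda,r]+\nu$ with $r_0=m_0$. Integrating the second equation and subtracting it from the first, we find
\[
\Ad_{k_s}(r_s-m_s)=\Ad_{b_s^{-1}}\Bigl((\delta b_s)b_s^{-1}-\int_0^s\dot b_ub_u^{-1}du\Bigr)\in\an .
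\]
Hence $w_s=\pr_\fk\Ad_{k_s}r_s$. By \eqref{eq:Z} the right side vanishes at $s=1$, so both $r_0$ and $r_1$ lie in $\fk$.

Let $r^c$ be the component of $r$ in the $c$-eigenspace of $\ad\lambda$. For $c>0$, put $p=r^c$ and $q=-(r^{-c})^\dagger$. Then
\[
\dot p=-cp+\nu^c,\qquad\dot q=cq+\nu^c,\qquad p_0=q_0,\qquad p_1=q_1 .
\]
Solving these equations gives
\[
p_0=-\int_0^1\frac{\sinh((1-u)c)}{\sinh c}\,\nu^c_u\,du,\qquad q_1=\int_0^1\frac{\sinh(uc)}{\sinh c}\,\nu^c_u\,du .
\]
Integrating $p$ forwards and $q$ backwards, we get $|p_s|,|q_s|\leq2\int_0^1|\nu^c_u|\,du$. By \eqref{eq:toda} and Lemma \ref{lem:length}, this is bounded independently of $c$ and $x$.

The component $r_s^0$ lies in $\fk$, and $\Ad_{k_s}r^0_s$ commutes with $x_s$. Thus $\delta x_s-x_s=[\tilde w_s,x_s]$ with $|\tilde w_s|\leq C$. Since $[\tilde w_s,\pr_\fa x_s]$ has no $\fa$-component,
\[
|Z\Pi(s)-\Pi(s)|=\Bigl|\int_0^s\pr_\fa[\tilde w_u,x_u]\,du\Bigr|\leq C\int_0^1|x_u^+|\,du .
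\]
A second application of Lemma \ref{lem:length} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(i)]
The $t$-derivative of $t^{-1}\Pi_{\gw^0_t(x)}(s)$ is $t^{-2}(Z\Pi(s)-\Pi(s))$, which is at most $C/t^2$ in norm. So the limit exists with the stated error. It is continuous, being a uniform limit of continuous maps.
\end{proof}

\subsection{Action-angle coordinates on every orbit}

Fix a dominant $\lambda\neq0$. Then $\cO_\lambda\cong G/P$, where $\operatorname{Lie}P$ is the sum of the nonnegative eigenspaces of $\ad\lambda$. Let $d$ be its complex dimension. The next lemma is known for real flag manifolds \cite{CSS,MT}; we include the proof in our setting.

\begin{lemma}\label{lem:portrait}
For each $\nu\in W\lambda$ there is a smooth map $\Psi_\nu$ from a vector space to $\cO_\lambda$ that sends $0$ to $\nu$, is a local diffeomorphism at $0$, and intertwines a hyperbolic linear flow with the Toda flow. The stable and unstable manifolds of $\nu=w\lambda$ are the cells $BwP/P$ and $B_-wP/P$. In particular, stable and unstable manifolds meet transversally.
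\end{lemma}

\begin{proof}
Let $Y$ range over the sum of the root spaces $\fg_{-\alpha}$ with $\alpha>0$ and $\alpha(\nu)\neq0$. Put $\Psi_\nu(Y)=\Ad_\kappa\nu$, where $\kappa$ is the $K$-component of $e^Y$. The differential $Y\mapsto[Y-Y^\dagger,\nu]$ at $0$ is bijective. Since $AN\,e^Ye^{u\nu}=AN\exp(e^{-u\ad\nu}Y)$, we have $\tau_u\Psi_\nu(Y)=\Psi_\nu(e^{-u\ad\nu}Y)$.

Let $k\in AN\,wp$ with $p\in P$. Then $AN\,ke^{u\lambda}=AN\,w\,e^{-u\lambda}pe^{u\lambda}$. As $u\to\infty$, $e^{-u\lambda}pe^{u\lambda}$ converges to an element $l$ of the centralizer of $\lambda$. The $K$-component of $wl$ takes $\lambda$ to $w\lambda$, so $x_u\to w\lambda$. Likewise, $x_u\to w\lambda$ as $u\to-\infty$ if $k\in BwP_-$, where $P_-$ is the opposite parabolic subgroup. The Cartan involution shows that $K\cap BwP_-=K\cap B_-wP$. Each family of cells partitions $G/P$, so these are the full stable and unstable manifolds. Schubert cells and opposite cells are transverse \cite{Br}.
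\end{proof}

Fix a maximal chain $\lambda=\nu_0<\nu_1<\dots<\nu_d$. Consecutive elements $\nu_{j-1},\nu_j$ differ by a reflection and are the poles of a $T$-invariant sphere, of symplectic area $2\pi\kappa_j>0$. On this sphere the Toda flow is that of $SU(2)$: the longitude $\phi$ is constant, and the height is a hyperbolic tangent of time. Let $c_j(u,\phi)$ be the trajectory that crosses the equator at $u=0$. Then $\omega(\partial_uc_j,\partial_\phi c_j)$ is even in $u$ and decays exponentially. We orient $\phi$ so that its integral over $u\in\R$ is $-\kappa_j$.

The following is a version of the usual gluing construction of Morse theory \cite{Sch}.

\begin{lemma}\label{lem:glue}
There is an open embedding $(\sigma,\phi)\mapsto y\in\cO_\lambda$, defined for $\phi\in T^d$ and for all $\sigma\in\R^d$ whose smallest gap $g=\min_j(\sigma_{j+1}-\sigma_j)$ is large, such that
\[
\tau_uy=c_j(u-\sigma_j,\phi_j)+O(e^{-\varepsilon g})
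\]
for some $\varepsilon>0$, with all derivatives. This holds for $u$ within two thirds of the way from $\sigma_j$ to $\sigma_{j\pm1}$, where $\sigma_0=-\infty$ and $\sigma_{d+1}=\infty$.
\end{lemma}

\begin{proof}
Write $\Psi_j(p,q)$ for $\Psi_{\nu_j}$, with linear flow $(e^{-uA_j}p,e^{uB_j}q)$ and $A_j,B_j$ positive. The variables $p$ and $q$ have real dimensions $2j$ and $2(d-j)$. By equivariance, $\Psi_j$ is invertible near every compact subset of the stable or unstable subspace. This defines coordinates $(p^j,q^j)$ near the equators of the $j$-th and $(j+1)$-th spheres.

Let $\Sigma_j$ be a neighborhood of the $j$-th equator in the level set of the increasing function of Lemma \ref{lem:length}. Extend the longitude to a smooth function $\phi_j$ on $\Sigma_j$. Near this equator, the sphere is the transverse intersection of $\{p^{j-1}=0\}$ and $\{q^j=0\}$. So $(p^{j-1},q^j,\phi_j)$ are coordinates on $\Sigma_j$.

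We seek points $y_j\in\Sigma_j$, with prescribed $\phi_j$, such that $\tau_{g_j}y_j=y_{j+1}$, where $g_j=\sigma_{j+1}-\sigma_j$. It suffices to solve
\[
p^j(y_{j+1})=e^{-g_jA_j}p^j(y_j),\qquad q^j(y_j)=e^{-g_jB_j}q^j(y_{j+1}),\qquad1\leq j<d .
\]
The left sides are exactly the unknown coordinates. Treat the matrices $e^{-g_jA_j}$ and $e^{-g_jB_j}$ as small parameters. The implicit function theorem gives a solution that is smooth in $\phi$ and in these parameters, and that vanishes with the parameters.

Put $y=\tau_{-\sigma_1}y_1$. For $1\leq j<d$ and $u\in[\sigma_j,\sigma_{j+1}]$,
\[
\tau_uy=\Psi_j\bigl(e^{-(u-\sigma_j)A_j}p^j(y_j),\ e^{-(\sigma_{j+1}-u)B_j}q^j(y_{j+1})\bigr).
\]
The same formula, with one argument absent, holds for $u\leq\sigma_1$ and for $u\geq\sigma_d$. This gives the estimate. Finally, $\sigma_j$ is the unique time at which $\tau_uy$ meets $\Sigma_j$, and it does so transversally. So $(\sigma,\phi)$ is a smooth function of $y$, and the map is an open embedding.
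\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(ii)]
Use $(r,\sigma,\phi)\mapsto\Exp(ry)$ as a chart on the $Z$-invariant manifold $\Exp(\R_{>0}\cO_\lambda)$, and let
\[
\cD=\{0<\sigma_1<\dots<\sigma_d<r\}\times T^d .
\]
Put $y_u=\tau_uy$. For $x=ry$ we have $x_u=r\,y_{ru}$. So \eqref{eq:average} and Lemma \ref{lem:glue} give, on the leaves,
\[
\omega_D=\int_0^r\tau_u^*\omega\,du\approx\sum_j\kappa_j\,d\sigma_j\wedge d\phi_j .
\]
Apply \eqref{eq:star} to $\cE=r\partial_r+\sum\sigma_j\partial_{\sigma_j}$ and a coordinate field $v$ tangent to the leaves:
\begin{align*}
\omega_D(\cE-Z,v)&=\int_0^r\omega\Bigl(u\,\partial_uy_u+\sum_j\sigma_j\partial_{\sigma_j}y_u,\ vy_u\Bigr)du\\
&\approx\sum_j\int_\R(u-\sigma_j)\,\omega(\partial_uc_j,\,vc_j)\,du ,
\end{align*}
where $c_j=c_j(u-\sigma_j,\phi_j)$. The last integrand vanishes for $v=\partial_{\sigma_j}$ and is odd in $u-\sigma_j$ for $v=\partial_{\phi_j}$. Hence $Z\approx\cE$.

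By Lemma \ref{lem:limit}, the maps $(\sigma/t,\phi)\circ\gw_t^0$ converge on an open subset of $\cO_\lambda$ to a diffeomorphism $(s,\phi)$ onto $\{0<s_1<\dots<s_d<1\}\times T^d$. Since $\gw^0_t$ pulls $\omega_D/t$ back to $\omega$, we have $\omega=\sum\kappa_j\,ds_j\wedge d\phi_j$ on this subset. By \eqref{eq:toda} and Lemma \ref{lem:glue}, $\Pi^\infty$ has velocity $\nu_j$ on $(s_j,s_{j+1})$, where $s_0=0$ and $s_{d+1}=1$.

Different chains give different paths, so the corresponding open sets are disjoint. Their total volume is $\sum\prod_j(2\pi\kappa_j)/d!$, summed over maximal chains. Chevalley's formula \cite{Br} says that the intersection of $[\omega]$ with a Schubert class is the sum of the Schubert classes it covers, weighted by the areas of the connecting spheres. Applying it $d$ times shows that the total volume is that of $\cO_\lambda$. So the charts have full measure and are dense. By continuity and compactness, $\Pi^\infty(\cO_\lambda)$ is the closure of the set of paths obtained above, which is the set of all Lakshmibai-Seshadri paths of shape $\lambda$.
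\end{proof}

\section{Convergence of cluster coordinates for $\gw^0$}\label{s6}

We return to the chart of Section \ref{s3}, with $(k,\lambda)=\mathsf s(\zeta,\varphi)$. We first show that $Z$ needs no correction away from finitely many hypersurfaces. We then compute the limiting action coordinates from the path.

\subsection{Existence of the limit}

Choose orthonormal weight bases $(\epsilon_\gamma)$ of $V_1,\dots,V_n$, and write $k^{-1}v_i=\sum_\gamma P_\gamma\epsilon_\gamma$. By Lemma \ref{lem:chart}, in the original cluster coordinates,
\[
P_\gamma=\sum_\ell e^{\ell(\zeta)}g_{\gamma,\ell}(\varphi).
\]
The $g_{\gamma,\ell}$ are trigonometric polynomials, and $\ell$ runs over a monoid generated by finitely many linear forms that are negative on $\cC$. By Dickson's lemma there is a finite set $\Lambda_\gamma$ of exponents with $g_{\gamma,\ell}\neq0$, such that every other exponent occurring in $P_\gamma$ is smaller on $\cC$ than one of these.

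Consider the finitely many lines
\begin{equation}\label{eq:lines}
u\longmapsto\ell(\zeta)+u\,\wt(\epsilon_\gamma)(\hw\zeta),\qquad\ell\in\Lambda_\gamma .
\end{equation}
Their crossing times are rational functions of $\zeta$, homogeneous of degree $0$. Let $\cD\subseteq\cC\times T^m$ be defined by two conditions. First, $g_{\gamma,\ell}(\varphi)\neq0$ for all $\gamma$ and $\ell\in\Lambda_\gamma$. Second, no equality holds between two slopes, two intercepts, two crossing times, or a crossing time and $0$ or $1$, unless it holds identically in $\zeta$. The set $\cD$ is open, invariant under scaling, and of full measure.

By Taylor's theorem, each nonzero $P_\gamma$ satisfies
\begin{equation}\label{eq:leading}
e^{-\ell_\gamma(\zeta)}P_\gamma\approx g_\gamma(\varphi)\neq0\qquad\text{on }\cD,
\end{equation}
where $\ell_\gamma$ is the largest element of $\Lambda_\gamma$ at $\zeta$ and $g_\gamma$ is its coefficient. The negligible change of coordinates made in Section \ref{s3} preserves \eqref{eq:leading}.

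\begin{proposition}\label{prop:generic}
On $\cD$ we have $Z\approx\cE+\sum S_a\,\partial/\partial\zeta_a$, with $S_a$ smooth and homogeneous of degree $0$ in $\zeta$. Moreover, the first derivatives of $k_u$ with respect to $(\zeta,\varphi)$ are bounded, uniformly for $u\in[0,1]$, $t$ large, and $\Delta_t(b)$ in a compact subset of $\cD$.
\end{proposition}

\begin{proof}
Work on the cone over a small neighborhood of a point of $\cD$. For each $i$, take the upper envelope of the lines \eqref{eq:lines} belonging to $V_i$. Let $u_1(\zeta)<\dots<u_N(\zeta)$ be all the corners of these envelopes. Cut $\R$ at fixed points into intervals $J_1,\dots,J_N$, with $u_j$ in the interior of $J_j$.

Let $\Gamma_{ij}$ be the set of $\gamma$ whose line lies on the $i$-th envelope at $u_j$. All other lines for $V_i$ are strictly below that envelope on $J_j$. By \eqref{eq:vector} and \eqref{eq:leading}, uniformly for $u\in J_j\cap[0,1]$, the vector $k_u^{-1}v_i$ differs by a negligible term from the unit vector in the direction of
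\[
\sum_{\gamma\in\Gamma_{ij}}e^{(u-u_j)\wt(\epsilon_\gamma)(\lambda)}\,g_\gamma(\varphi)\,\epsilon_\gamma .
\]
The map $k\mapsto(k^{-1}v_i)_i$ embeds $K$ in a product of unit spheres. Under this embedding we have shown that
\[
k_u\approx G_j\bigl((u-u_j)\lambda,\ \varphi\bigr),
\]
where $G_j$ takes values in the product of spheres and has bounded derivatives. Since $(u-u_j)\lambda$ is homogeneous of degree one in $\zeta$, this proves the second claim. Distinct weights take distinct values on $\lambda$, so $\partial_uG_j$ decays exponentially in $|u-u_j||\lambda|$.

The first integrand in \eqref{eq:star} is $\Theta_\lambda(\delta k_u,\delta'k_u)$, where $\Theta_\lambda$ is a $2$-form on $K$ that is linear in $\lambda$. Extend it to the product of spheres, still linearly in $\lambda$. Since $\cE u_j=0$ and $\cE\lambda=\lambda$, we have $\cE G_j=(u-u_j)\partial_uG_j$. Thus, for a constant vector field $v$ tangent to the leaves,
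\[
\omega_D(\cE-Z,v)\approx\sum_j\int_{J_j\cap[0,1]}(u-u_j)\,\Theta_\lambda(\partial_uG_j,\ vG_j)\,du .
\]

If $v$ has only $\zeta$-components, then $vG_j=-v(u_j)\,\partial_uG_j$, and the integrand vanishes. Now let $v=\partial/\partial\varphi_a$. The $j$-th integral is negligible if $u_j\notin[0,1]$. Otherwise, up to a negligible error, we may extend it to the whole line if $0<u_j<1$, and to a half-line ending at $u_j$ if $u_j\in\{0,1\}$. The substitution $u-u_j\mapsto(u-u_j)/t$ shows that the extended integral does not change under $\zeta\mapsto t\zeta$.

Hence $\omega_D(\cE-Z,v)\approx\sum S'_a\,d\varphi_a(v)$, with $S'_a$ smooth and homogeneous of degree $0$. The first claim now follows from $\pi\approx\pi_\infty$.
\end{proof}

Theorem \ref{thm:B}(iii) follows from Propositions \ref{prop:generic} and \ref{prop:criterion}. Write $(\zeta^\infty,\varphi^\infty)\colon\cU\to\cD$ for the limit map.

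\subsection{Continuous extension of the action coordinates}

Fix root vectors $E_\beta$. For a minor $\Delta_a(b)=(e_a,bv_i)$ and a continuous path $\Pi\colon[0,1]\to\fa$, put
\begin{equation}\label{eq:M}
\cM_a(\Pi)=w_0\varpi_i\bigl(\Pi(1)\bigr)+\max\ \sum_{j=1}^l\beta_j\bigl(\Pi(u_j)\bigr).
\end{equation}
The maximum is over the finitely many sequences of positive roots with $(e_a,E_{\beta_1}\cdots E_{\beta_l}v_i)\neq0$, and over $0\leq u_1\leq\dots\leq u_l\leq1$. The functional $\cM_a$ is positively homogeneous, and Lipschitz for the uniform norm. It is modelled on the formulas for string parameters in \cite{BZ,BBO}.

\begin{proposition}\label{prop:M}
If $\Delta_t(b)$ lies in a fixed compact subset of $\cD$ and $t$ is large, then $\log|\Delta_a(b)|=\cM_a(\Pi_b)+O(\sqrt t)$.
\end{proposition}

\begin{proof}
Write $\Pi=\Pi_b$ and $b_u=n_ue^{\Pi(u)}$. By \eqref{eq:toda}, $n_u^{-1}\dot n_u=2\Ad_{e^{\Pi(u)}}x_u^+$. Expand $n_1$ as a finite sum of iterated integrals, and $x_u^+$ in root vectors. Lemma \ref{lem:length} then gives $|\Delta_a(b)|\leq Ce^{\cM_a(\Pi)}$.

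For the reverse inequality, choose $(\beta_j,u_j)$ attaining the maximum. For $z\in\mathbb C^l$, put
\[
b(z)=\prod_{j=1}^l\bigl(b_{u_j}\exp(z_jE_{\beta_j})\,b_{u_j}^{-1}\bigr)\cdot b .
\]
Up to terms of higher weight, $\Ad_{b_u}E_\beta$ equals $e^{\beta(\Pi(u))}E_\beta$, and $bv_i$ equals $e^{w_0\varpi_i(\Pi(1))}v_i$. The higher terms do not contribute to the coefficient of $z_1\cdots z_l$ in the polynomial $\Delta_a(b(z))$, because $\sum\beta_j=\wt e_a-\wt v_i$. So this coefficient is exactly
\[
(e_a,E_{\beta_1}\cdots E_{\beta_l}v_i)\,e^{\cM_a(\Pi)} .
\]
By Cauchy's estimate, it suffices to show that $|\Delta_a(b(z))|\leq2|\Delta_a(b)|$ for $|z|\leq e^{-C\sqrt t}$.

Let $c_j$ be the initial part of the product $b(z)$, ending with the factor $b_{u_j}$. The right-trivialized derivative of $b(z)$ in $z_j$ is $\Ad_{c_j}E_{\beta_j}$. Substituting $b_u=ke^{u\lambda}k_u^{-1}$ gives
\[
b(z)=k\,e^{u_1\lambda}g_1\,e^{(u_2-u_1)\lambda}g_2\cdots g_l\,e^{(1-u_l)\lambda}\,k_1^{-1},\qquad g_j=1+O(|z|),
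\]
and similar expressions for $c_j$ and $c_j^{-1}b(z)$. For $s\geq0$, the operator $e^{-s\varpi(\lambda)}e^{s\lambda}$ on the representation with fundamental highest weight $\varpi$ has norm one and fixes the highest weight vector. So for small $|z|$, the norms of $c_j$, $c_j^{-1}b(z)$ and $b(z)$ in each fundamental representation are within a factor $2$ of the norms of $e^{u_j\lambda}$, $e^{(1-u_j)\lambda}$ and $e^\lambda$.

The triangle in $G/K$ with vertices $1$, $c_j$, $b(z)$ therefore has sides $u_j|\lambda|$, $(1-u_j)|\lambda|$ and $|\lambda|$, up to $O(1)$. Since $G/K$ is nonpositively curved and $|\lambda|=O(t)$, comparison with a Euclidean triangle shows that $c_j$ is within $O(\sqrt t)$ of the point $b(z)_{u_j}$ on the geodesic to $b(z)$. Hence
\[
\Ad_{c_j}E_{\beta_j}=\Ad_{b(z)_{u_j}}\eta,\qquad\eta\in\fn,\quad|\eta|\leq e^{C\sqrt t}.
\]

Let $f$ be the logarithm of the modulus, or the argument, of one of the cluster variables. By Lemma \ref{lem:lift}, the derivative of $f$ at a point $b$ in the right-trivialized direction $\Ad_{b_u}\eta$ is
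\[
\pair\eta{\pr_\fk\Ad_{b_u^{-1}}\nabla f}=\pair\eta{(X_fk_u)k_u^{-1}+\Ad_{k_u}\eta_f}.
\]
By Proposition \ref{prop:generic}, this is $O(|\eta|)$ on compact subsets of $\cD$. Apply this at the points $b(z)$. As long as $b(z)$ stays within a small fixed distance of $b$ in the chart $(\zeta,\varphi)$, its coordinates have $z$-derivatives at most $e^{C\sqrt t}$, after enlarging $C$. So for $|z|\leq e^{-2C\sqrt t}$ it does stay within that distance, and its coordinates change by $o(1)$. This is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(iv)]
Define $F_a(x)=\cM_a(\Pi^\infty_x)$. By part (i), $F$ is continuous on $\fk^*$. For $x\in\cU$, apply Proposition \ref{prop:M} to $b=\gw^0_t(x)$ and divide by $t$. This gives $F=\zeta^\infty$ on $\cU$.

By density, $F$ takes values in $\overline\cC$, and $\hw F(x)=\lambda$ for all $x\in\cO_\lambda$. So $F$ is proper. Its image is closed and contains a dense subset of $\cC$, so it is $\overline\cC$.

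For $\zeta\in\overline\cC$, let $\Psi(\zeta)$ be the path such that $w_0\varpi_i(\Psi(\zeta)(u))$ is the upper envelope of the lines \eqref{eq:lines} belonging to $V_i$. The map $\Psi$ is continuous. By \eqref{eq:vector} and \eqref{eq:leading}, $\Pi^\infty=\Psi\circ F$ on $\cU$, and hence on all of $\fk^*$. Thus each of $F$ and $\Pi^\infty$ is a function of the other, and they have the same fibers.
\end{proof}

\section{Conclusion}

The existence of a tropical limit is governed by the vector field that corresponds to the Euler field of $\fk^*$. The vector field \eqref{eq:Z} gives a single continuous fibration of $\fk^*$, which every reduced word describes in its own action coordinates. A Hamiltonian correction, depending on the word, extends the action-angle chart over the whole open cone.

Two questions are not settled here. First, for a fixed word, we do not know whether the diffeomorphism in Theorem \ref{thm:A} can be chosen so that its action coordinates also extend continuously to $\fk^*$. This is possible for $U(n)$ and the standard word by \cite{ALL}. Second, we have not compared the system of Theorem \ref{thm:B} with the Gelfand-Zeitlin systems or with the systems of \cite{HL}.

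\end{document}
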